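# Prediction Error Inference by Cross-Validation in High-Dimensional Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct confidence intervals for the test error of a cross-validated predictor when the number of predictors may be proportional to the sample size. In this regime, the stability conditions behind existing central limit theorems for cross-validation can fail. A moment equation splits the variance into the usual term and a trace that measures how pairs of observations affect each other's losses. Both terms can be estimated although the regression coefficients cannot. For smooth, strongly convex penalized regression, we prove asymptotically exact coverage for every number of folds. The predictors may have unknown covariance, and no model for the response is assumed. We also relate the undercoverage of the usual leave-one-out interval to the amount of overfitting.

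## 1. Introduction

How close is a cross-validation estimate to the error that a fitted predictor will make on new data? The usual answer treats the $n$ held-out losses as independent and divides their standard deviation by $\sqrt n$. These losses are dependent, because each observation helps to train the predictors on which others are tested. With few predictors, the dependence is often negligible. We study the case in which their number $p$ may be comparable to $n$.

Bengio and Grandvalet (2004) showed that the variance of $K$-fold cross-validation has no universally unbiased estimator. Asymptotic inference was developed by Dudoit and van der Laan (2005), Austern and Zhou (2020) and Bayle et al. (2020); Lei (2025) gives a survey. These results rely on convergence or stability of the fitted rule. In Bayle et al. (2020), the mean squared effect of one training observation on a centred test loss must be $o(1/n)$, relative to the loss variance. When $p\asymp n$, this effect is typically of exact order $1/n$. Bates et al. (2024) documented severe undercoverage of the usual interval in high dimensions. They proposed nested cross-validation as a remedy, without a theorem on its coverage.

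Point estimation is better understood when $p\asymp n$. Leave-one-out cross-validation is consistent for ridge regression (Patil et al., 2021), and its mean squared error is $O(1/n)$ for a broad class of penalized models (Rad et al., 2020). Rad and Maleki (2020) gave a fast approximation, and Bellec (2023) estimated the test error under Gaussian designs. Li et al. (2021) derived the fluctuations of the risk of minimum-norm least squares. To our knowledge, no limit law for the cross-validation error, and no standard error with proven coverage, has been available for general penalized regression in this regime.

Our approach has a parallel in variance-component inference. Building on Dicker (2014), Hu, Li and Li (2025) obtained intervals for the explained fraction of variance without consistent coefficient estimates. They express the estimation error through centred quadratic forms and estimate its variance through traces. In their random-effects models, normality follows because the operator norm of each form is small relative to its Frobenius norm. A similar structure appears in cross-validation. The matrix of the quadratic form is replaced by the matrix that records the effect of each training observation on each held-out loss.

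Our first result applies to general algorithms. It gives an exact variance equation and an explicit normal approximation bound, and it does not require the dependence between losses to be negligible. The variance equation uses a deletion argument from stability theory (Rogers and Wagner, 1978; Kumar et al., 2013). It is a discrete counterpart of the second-order Stein formula of Bellec and Zhang (2021). The bound uses Stein's method in the perturbative manner of Chatterjee (2008).

Our main result concerns penalized regression with smooth losses and smooth, strongly convex penalties, including ridge-penalized linear and logistic regression. We prove a normal approximation at rate $n^{-1/2+\epsilon}$ and give an estimable correction to the standard error. The corrected interval has asymptotically exact coverage, uniformly in the number of folds. For leave-one-out cross-validation, it covers the test error of the predictor fitted to all the data.

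Finally, we determine the sign and size of the leave-one-out correction. It is asymptotically nonnegative, and it is bounded below in terms of the gap between test and training error. For ridge regression, the limiting coverage of the usual interval can be arbitrarily close to zero.

### 1.1 Organization of the paper

Section 2 treats general algorithms. Section 3 gives confidence intervals for penalized regression, and Section 4 examines the usual interval. Section 5 discusses the scope of the results. All proofs are in the Supplementary Material.

## 2. Inference for general algorithms

### 2.1 Model, target, and point estimation

Let $Z_1,\ldots,Z_n$ be i.i.d., let $Z$ be an independent copy, and write $[n]=\{1,\ldots,n\}$. A deterministic algorithm, which ignores the order of its inputs, is trained on $(Z_k)_{k\in A}$ for a set $A\subset[n]$. The resulting rule has loss $\phi_A(Z)$ at $Z$. Its test error is $R_A=\mathrm E_Z\,\phi_A(Z)$, where $\mathrm E_Z$ averages over $Z$ only.

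Split $[n]$ into $K$ folds of equal size, $2\le K\le n$. Let $A_j$ be the complement of the fold containing $j$. The held-out losses, the estimate and its target are
$$
\ell_j=\phi_{A_j}(Z_j),\qquad
\widehat{\mathrm{Err}}=\frac1n\sum_j\ell_j,\qquad
\mathrm{Err}=\frac1n\sum_jR_{A_j}.
$$
Thus $\mathrm{Err}$ is the average test error of the $K$ fitted rules, as in Bayle et al. (2020). With $\xi_j=\ell_j-R_{A_j}$, the scaled estimation error is
$$
S=\sqrt n\,(\widehat{\mathrm{Err}}-\mathrm{Err})=n^{-1/2}\sum_j\xi_j .
$$

### 2.2 Variance decomposition and normal approximation

We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_F$ for the Frobenius norm. The standard normal law has distribution function $\Phi$ and quantiles $z_u$. The Wasserstein distance $d_W$ is the largest difference in the expectation of a 1-Lipschitz function.

For $j\ne k$, let $\ell_j^k$ and $\xi_j^k$ be the versions of $\ell_j$ and $\xi_j$ with training set $A_j\setminus\{k\}$. The effect of observation $k$ on loss $j$ is
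$$
D_{jk}=\ell_j-\ell_j^k,\qquad \delta_{jk}=\xi_j-\xi_j^k .
$$
Both quantities vanish when $j$ and $k$ share a fold. Define
$$
\tau^2=\mathrm E\,\xi_1^2,\qquad
\kappa=\frac1n\sum_{j\ne k}\mathrm E(\delta_{jk}\delta_{kj}),\qquad
\sigma^2=\tau^2+\kappa .
\tag{1}
$$
The usual standard error accounts only for $\tau^2$. The term $\kappa$ is the expected normalized trace of the square of the matrix $(\delta_{jk})$, taken with zero diagonal. The normal approximation also involves
$$
V=\frac1n\sum_j\xi_j^2+\frac1n\sum_{j\ne k}\delta_{jk}\delta_{kj},\qquad
U_k=\xi_k+\sum_{j:\,j\ne k}\delta_{jk},\qquad
Q_j=\sum_{k:\,k\ne j}\xi_k^j\,\delta_{jk}.
$$

**Theorem 1 (Normal approximation for general algorithms).** *Suppose that all $\ell_j$ and $\ell_j^k$ have finite third absolute moments. Then $\mathrm ES=0$ and*
$$
\operatorname{var}(S)=\sigma^2\ge\operatorname{var}\{\mathrm E(\ell_1\mid Z_1)\}.
$$
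*If $\sigma>0$, then*
$$
d_W\{S/\sigma,\mathcal N(0,1)\}\le
\mathrm E\left|\frac V{\sigma^2}-1\right|
+\frac{\mathrm E(|\xi_1|U_1^2)+2\,\mathrm E|Q_1U_1|}{\sigma^3\sqrt n}.
\tag{2}
$$

*Remark.* By Cauchy–Schwarz, $|\kappa|\le n\max_{j,k}\mathrm E\delta_{jk}^2$. Stability of order $o(1/n)$ therefore forces $\kappa\to0$, whereas (2) allows $\kappa$ to be as large as $\tau^2$ or larger.

The term $Q_j$ plays the part of the operator norm in Hu, Li and Li (2025). To see this, take independent signs $\varepsilon_j$ and a symmetric matrix $M$ with zero diagonal. Put $\xi_j=\varepsilon_j\sum_kM_{jk}\varepsilon_k$, and let $\xi_j^k$ omit the $k$th term. Then $\operatorname{var}(S)=2\|M\|_F^2/n$ and $Q_j=\varepsilon_j\sum_{l\ne j}(M^2)_{jl}\varepsilon_l$. When $\operatorname{var}(S)\asymp1$, the root mean square of the $Q_j/\sqrt n$ is $O(\|M\|/\|M\|_F)$.

## 3. Inference for penalized regression

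### 3.1 Model and estimation

Let $Z=(x,y)$, with $x\in\mathbb R^p$ and $y$ of fixed dimension. We allow a fixed number $q$ of fits. For $m\le q$, let $\theta_A^m$ minimize
$$
F_A^m(\theta)=\sum_{k\in A}L_m(y_k,x_k^\top\theta)+\sum_{i=1}^p\rho_{mi}(\theta_i),
$$
and let $G_A^m=\{\nabla^2F_A^m(\theta_A^m)\}^{-1}$. The test loss is
$$
\phi_A(Z)=\phi(y,x^\top\theta_A^1,\ldots,x^\top\theta_A^q).
$$
Taking $q=1$ evaluates one predictor. Taking $q=2$ and a difference of losses compares two methods. Several responses can also be fitted separately and evaluated together.

Primes denote derivatives in the linear predictor, and $\phi_{A,m}(Z)$ is the partial derivative of the test loss in its $m$th prediction. The constants $c,C,C_\nu>0$ below do not depend on $n$.

**Condition 1.** We have $p\le Cn$, and $\mathrm E\exp\{n(u^\top x)^2/C^2\}\le2$ for every unit vector $u$. Also, $\mathrm E\|y\|^\nu\le C_\nu$ for every $\nu\ge1$.

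**Condition 2.** Each $L_m(y,\cdot)$ is convex and $|L_m'(y,0)|\le C(1+\|y\|)$. Each penalty satisfies $|\rho_{mi}'(0)|\le C$ and $\rho_{mi}''\ge c$. The functions $L_m(y,\cdot)$ and $\rho_{mi}$ have continuous derivatives of orders two, three and four bounded by $C$.

**Condition 3.** The function $\phi(y,t)$ is three times continuously differentiable in $t\in\mathbb R^q$. It and these derivatives are bounded by $C(1+\|y\|+\|t\|)^C$.

Condition 1 describes a sub-Gaussian predictor vector divided by $\sqrt n$. Its coordinates may be dependent, its covariance may be singular, and the conditional law of $y$ is unrestricted apart from moments. Condition 2 includes the squared, logistic and pseudo-Huber losses, with a ridge or smoothed elastic-net penalty.

### 3.2 Standard errors and confidence intervals

Let $\mathcal P$ be a nonempty, nonrandom set of pairs $\{j,k\}$ with $j$ and $k$ in different folds. Suppose that each index belongs to at most $C|\mathcal P|/n$ pairs. We estimate the two terms in (1) by
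$$
\hat\tau^2=\frac1n\sum_j(\ell_j-\widehat{\mathrm{Err}})^2,\qquad
\hat\kappa=\frac{n(1-1/K)}{|\mathcal P|}\sum_{\{j,k\}\in\mathcal P}D_{jk}D_{kj},\qquad
\hat\sigma^2=\hat\tau^2+\hat\kappa .
\tag{3}
$$
One may use all eligible pairs. For leave-one-out cross-validation, $\lfloor n/2\rfloor$ disjoint pairs suffice, and each needs one additional fit.

Refitting can be avoided by a Newton step of the kind used by Rad and Maleki (2020). For $k\in A_j$, put
$$
\widetilde D_{jk}=-\sum_{m=1}^q\phi_{A_j,m}(Z_j)\,
\frac{L_m'(y_k,x_k^\top\theta_{A_j}^m)\;x_j^\top G_{A_j}^mx_k}
{1-L_m''(y_k,x_k^\top\theta_{A_j}^m)\,x_k^\top G_{A_j}^mx_k}.
\tag{4}
$$
This uses only the fits that cross-validation has already computed.

**Theorem 2 (Studentized inference for penalized regression).** *Suppose that Conditions 1–3 hold, and compute $\hat\kappa$ from either $D_{jk}$ or $\widetilde D_{jk}$. For every $\epsilon>0$, uniformly in $2\le K\le n$,*
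$$
\mathrm E|\hat\tau^2-\tau^2|+\mathrm E|\hat\kappa-\kappa|=O(n^{-1/2+\epsilon}),\qquad
\mathrm E|\mathrm{Err}-R_{[n]}|=O(n^\epsilon/K).
\tag{5}
$$
*If also $\sigma^2\ge c$, then*
$$
d_W\left\{\frac{\sqrt n(\widehat{\mathrm{Err}}-\mathrm{Err})}{\sigma},\,\mathcal N(0,1)\right\}=O(n^{-1/2+\epsilon}),
\tag{6}
$$
$$
\sup_z\left|\operatorname{pr}\left\{\frac{\sqrt n(\widehat{\mathrm{Err}}-\mathrm{Err})}{\hat\sigma}\le z\right\}-\Phi(z)\right|=O(n^{-1/4+\epsilon}).
\tag{7}
$$
*For $K=n$, (6) and (7) also hold with $R_{[n]}$ in place of $\mathrm{Err}$. The implied constants depend only on $\epsilon$, $q$ and the constants in the assumptions.*

The interval
$$
\widehat{\mathrm{Err}}\pm z_{1-\alpha/2}\,\hat\sigma/\sqrt n
$$
therefore has coverage $1-\alpha+O(n^{-1/4+\epsilon})$. On the event $\hat\sigma^2\le0$, whose probability is $O(n^{-1/2+\epsilon})$, the studentized statistic may be defined arbitrarily.

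*Remark.* By Theorem 1, the condition $\sigma^2\ge c$ holds whenever $\operatorname{var}\{\mathrm E(\ell_1\mid Z_1)\}\ge c$. No convergence of $p/n$ or of the predictor spectrum is needed. When $\kappa\to0$, the interval agrees asymptotically with the usual one justified by Bayle et al. (2020). Theorem 2 remains valid when $\kappa$ does not vanish.

### 3.3 The explained fraction on new data

Suppose that $y\in\mathbb R^q$ and $\phi(y,t)=\|y-t\|^2$. Let $T=\operatorname{tr}\operatorname{cov}(y)$ and $\hat T=n^{-1}\sum_j\|y_j-\bar y\|^2$. The fraction of variation explained on new data and its estimate are
$$
r^2=1-\mathrm{Err}/T,\qquad \hat r^2=1-\widehat{\mathrm{Err}}/\hat T .
$$
Let $\hat\sigma_r^2$ be the sum of $\hat\kappa$ and the empirical variance of $\ell_j-(1-\hat r^2)\|y_j-\bar y\|^2$.

**Corollary 1 (Explained fraction).** *Suppose that Conditions 1 and 2 hold and $T\ge c$. Put $b=\mathrm E(\mathrm{Err})/T$, and suppose that the variance (1) for the test loss $\|y-t\|^2-b\|y-\mathrm Ey\|^2$ is at least $c$. Then*
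$$
\sqrt n\,\hat T(\hat r^2-r^2)/\hat\sigma_r\Longrightarrow\mathcal N(0,1).
$$

*Remark.* Hu, Li and Li (2025) study the fraction explained by the true linear signal. Corollary 1 concerns the fraction achieved by fitted predictors, and it does not require knowledge of the predictor covariance.

## 4. Coverage of the usual interval

### 4.1 Sign and size of the correction

By (5) and (6), when $\sigma^2\ge c$ the interval $\widehat{\mathrm{Err}}\pm z_{1-\alpha/2}\hat\tau/\sqrt n$ has coverage
$$
2\Phi(z_{1-\alpha/2}\,\tau/\sigma)-1+o(1).
\tag{8}
$$
We now evaluate $\kappa$ for leave-one-out cross-validation of one fit, dropping the index $m$. For $h\ge0$, let $s(y,t,h)$ be the unique solution of
$$
s=-L'(y,t+hs).
\tag{9}
$$
Write $s_A(Z)=s(y,x^\top\theta_A,x^\top G_Ax)$, and define
$$
B_A=\mathrm E_Z\{\phi'(y,x^\top\theta_A)\,s_A(Z)\,xx^\top\},\qquad
\omega=\mathrm E\Big\{R_{[n]}-\frac1n\sum_j\phi_{[n]}(Z_j)\Big\}.
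$$
The number $\omega$ is the expected gap between test and training error.

**Theorem 3 (Size of the leave-one-out correction).** *Suppose that Conditions 1–3 hold, with $q=1$ and $K=n$. For $A=\{3,\ldots,n\}$ and every $\epsilon>0$,*
$$
\kappa=n\,\mathrm E\big\|G_A^{1/2}B_AG_A^{1/2}\big\|_F^2+O(n^{-1/2+\epsilon}).
\tag{10}
$$
*If also $\phi=L$ and $p\ge cn$, then*
$$
\kappa\ge\frac np\,\omega^2-O(n^{-1/2+\epsilon}).
\tag{11}
$$

*Remark.* By (8) and (10), the usual interval is never asymptotically conservative in this setting. Under the conditions of (11), suppose that $\omega$ stays away from zero. Since $\tau^2$ is bounded, the coverage then stays strictly below $1-\alpha$, and stability of order $o(1/n)$ fails. This proves, for the present class of methods, the kind of undercoverage observed by Bates et al. (2024).

### 4.2 Ridge regression

**Corollary 2 (Limiting coverage for ridge regression).** *Let $p=n=K$, $x\sim\mathcal N(0,I_p/n)$ and $y=x^\top\theta^*+\varepsilon$. Suppose that $\|\theta^*\|^2\le Cn$ and that $\varepsilon$ is an independent centred Gaussian variable with fixed positive variance. Take $L=(y-t)^2/2$, $\rho_i(\theta_i)=\lambda\theta_i^2/2$ with fixed $\lambda>0$, and $\phi=(y-t)^2$. If $\mu>0$ solves $\mu(1+\mu)=1/\lambda$, then*
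$$
\frac{\sigma^2}{\tau^2}\to1+\frac{2\mu^2}{1+2\mu}.
$$

The following values are limits calculated from this formula and (8), at nominal level 95%.

| $\lambda$ | Limit of $\sigma^2/\tau^2$ | Usual interval | Corrected interval |
|---|---|---|---|
| $1/2$ | $5/3$ | 87% | 95% |
| $1/6$ | $13/5$ | 78% | 95% |
| $1/20$ | $41/9$ | 64% | 95% |

The limiting coverage of the usual interval tends to zero as $\lambda\downarrow0$.

## 5. Discussion

In high dimensions, two observations influence each other's losses by an amount of order $n^{-1/2}$. There are of order $n^2$ such pairs, so their combined effect on the variance is comparable to that of the individual losses. The effect is spread over many directions, which preserves normality. It can also be measured by deleting observations, so inference needs no estimate of the coefficients or of the predictor covariance.

Coverage refers to repeated samples, in which the target changes with the fitted rule. We do not give an interval for the test error averaged over training samples. For fixed $K$, the target is the error of the rules trained within the folds, which can differ appreciably from that of the full fit. Tuning parameters are fixed in advance.

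Theorem 1 has no smoothness assumption, but our bounds on its right-hand side do. Theorem 2 does not cover the exact lasso penalty, unpenalized fits, misclassification loss or heavy-tailed predictors. These cases would require different estimates of $U_k$, $Q_j$ and $V$.

## References

Austern, M. and Zhou, W. (2020). Asymptotics of cross-validation. arXiv:2001.11111.

Bates, S., Hastie, T. and Tibshirani, R. (2024). Cross-validation: what does it estimate and how well does it do it? *J. Amer. Statist. Assoc.* 119.

Bayle, P., Bayle, A., Janson, L. and Mackey, L. (2020). Cross-validation confidence intervals for test error. *NeurIPS* 33.

Bellec, P. C. (2023). Out-of-sample error estimation for M-estimators with convex penalty. *Inf. Inference* 12.

Bellec, P. C. and Zhang, C.-H. (2021). Second-order Stein: SURE for SURE and other applications in high-dimensional inference. *Ann. Statist.* 49.

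Bengio, Y. and Grandvalet, Y. (2004). No unbiased estimator of the variance of K-fold cross-validation. *J. Mach. Learn. Res.* 5.

Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities*. Oxford University Press.

Chatterjee, S. (2008). A new method of normal approximation. *Ann. Probab.* 36.

Chen, L. H. Y., Goldstein, L. and Shao, Q.-M. (2011). *Normal Approximation by Stein's Method*. Springer.

Dicker, L. H. (2014). Variance estimation in high-dimensional linear models. *Biometrika* 101.

Dudoit, S. and van der Laan, M. J. (2005). Asymptotics of cross-validated risk estimation in estimator selection and performance assessment. *Stat. Methodol.* 2.

El Karoui, N. (2018). On the impact of predictor geometry on the performance on high-dimensional ridge-regularized generalized robust regression estimators. *Probab. Theory Related Fields* 170.

Hu, X., Li, Z. and Li, X. (2025). Signal-to-noise ratio inference for multivariate high-dimensional linear models. arXiv:2506.10370.

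Kumar, R., Lokshtanov, D., Vassilvitskii, S. and Vattani, A. (2013). Near-optimal bounds for cross-validation via loss stability. *ICML*.

Lei, J. (2025). A modern theory of cross-validation through the lens of stability. arXiv:2505.23592.

Li, Z., Xie, C. and Wang, Q. (2021). Asymptotic normality and confidence intervals for prediction risk of the min-norm least squares estimator. *ICML*.

Marchenko, V. A. and Pastur, L. A. (1967). Distribution of eigenvalues for some sets of random matrices. *Math. USSR-Sb.* 1.

Patil, P., Wei, Y., Rinaldo, A. and Tibshirani, R. J. (2021). Uniform consistency of cross-validation estimators for high-dimensional ridge regression. *AISTATS*.

Rad, K. R. and Maleki, A. (2020). A scalable estimate of the out-of-sample prediction error via approximate leave-one-out cross-validation. *J. R. Stat. Soc. B* 82.

Rad, K. R., Zhou, W. and Maleki, A. (2020). Error bounds in estimating the out-of-sample prediction error using leave-one-out cross validation in high-dimensions. *AISTATS*.

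Rogers, W. H. and Wagner, T. J. (1978). A finite sample distribution-free performance bound for local discrimination rules. *Ann. Statist.* 6.

---

# Supplementary Material

## Organization of the supplementary material

Section S1 collects a covariance identity and moment bounds. Section S2 proves Theorem 1. Section S3 bounds each term of (2) for penalized regression and proves Theorem 2 and Corollary 1. Section S4 proves the results of Section 4.

## S1. Preliminaries

### S1.1 A covariance identity

For an index set $e$, call a random variable *centred in $e$* if it has conditional mean zero given the observations outside $e$.

**Lemma 1 (Deletion identity).** *Let $e$ and $e'$ be disjoint. Suppose that $\eta,\tilde\eta$ are centred in $e$ and $\eta',\tilde\eta'$ are centred in $e'$, all with finite variance. If $\tilde\eta$ does not involve the observations in $e'$, and $\tilde\eta'$ does not involve those in $e$, then*
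$$
\mathrm E(\eta\eta')=\mathrm E\{(\eta-\tilde\eta)(\eta'-\tilde\eta')\}.
$$

*Proof.* Conditioning on the observations outside $e'$ gives $\mathrm E(\tilde\eta\eta')=\mathrm E(\tilde\eta\tilde\eta')=0$. Conditioning on those outside $e$ gives $\mathrm E(\eta\tilde\eta')=0$. ∎

We also use the Efron–Stein inequality (Boucheron et al., 2013, Section 3.1). If $F$ is a square-integrable function of independent observations and $F_k$ does not involve the $k$th, then
$$
\operatorname{var}(F)\le\sum_k\mathrm E(F-F_k)^2 .
$$

### S1.2 Moment bounds

For a deterministic $\beta_n>0$, write $Y\prec\beta_n$ or $Y=O_\prec(\beta_n)$ if
$$
(\mathrm E|Y|^\nu)^{1/\nu}\le C_{\nu,\epsilon}\,n^\epsilon\beta_n
\qquad\text{for all }\nu\ge1,\ \epsilon>0,
$$
uniformly over the indices and training sets on which $Y$ depends. Such bounds add by Minkowski's inequality and multiply by Hölder's inequality. They are preserved by conditional expectation and by maxima over polynomially many terms. The value of $\epsilon$ may change from line to line.

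Assume Condition 1. If a vector $b$ and a matrix $M$ are independent of $x$, with $\|b\|\prec\beta_n$ and $\|M\|_F\prec\beta_n$, then
$$
b^\top x\prec\beta_nn^{-1/2},\qquad \|Mx\|\prec\beta_nn^{-1/2}.
\tag{S1}
$$
The first bound is the conditional sub-Gaussian moment bound. The second follows by applying it to the rows of $M$ and using Minkowski's inequality. In particular, $\|x\|\prec1$.

For any square-integrable scalar $g$, possibly dependent on $x$, Cauchy–Schwarz in each unit direction gives
$$
\|\mathrm E(gx)\|\le Cn^{-1/2}(\mathrm Eg^2)^{1/2},\qquad
\|\mathrm E(gxx^\top)\|\le Cn^{-1}(\mathrm Eg^2)^{1/2}.
\tag{S2}
$$

Let $X$ have rows $x_k^\top$. For a unit vector $u$, Markov's inequality gives $\operatorname{pr}(\|Xu\|^2>t)\le2^ne^{-nt/C^2}$. The unit sphere has a $1/2$-net with at most $5^p$ points, so
$$
\operatorname{pr}(\|X\|^2>4t)\le5^p2^ne^{-nt/C^2}.
$$
Since $p\le Cn$, every moment of $\|X\|$ is bounded uniformly in $n$.

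## S2. Proof of Theorem 1

*Variance.* The variables $\xi_j$ and $\xi_j^k$ are centred in $\{j\}$, and $\xi_j^k$ does not involve $Z_k$. Lemma 1 gives $\mathrm E(\xi_j\xi_k)=\mathrm E(\delta_{jk}\delta_{kj})$ for $j\ne k$. Hence $\mathrm ES=0$ and $\mathrm ES^2=\mathrm EV=\sigma^2$.

Let $g_j=\mathrm E(\xi_j\mid Z_j)=\mathrm E(\ell_j\mid Z_j)-\mathrm E\ell_j$ and $S_0=n^{-1/2}\sum_jg_j$. For $j\ne k$, we have $\mathrm E(\xi_jg_k)=0$. Thus $\mathrm E(SS_0)=\mathrm ES_0^2=\mathrm Eg_1^2$, and Cauchy–Schwarz gives $\sigma^2\ge\mathrm Eg_1^2$.

*Normal approximation.* By scaling, assume $\sigma=1$. For a 1-Lipschitz function $h$ and a standard normal $N$, Stein's equation
$$
f'(z)-zf(z)=h(z)-\mathrm Eh(N)
$$
has a solution with $|f'|\le1$ and $|f''|\le2$ (Chen et al., 2011, Lemma 2.4).

Put $S^k=n^{-1/2}\sum_{j\ne k}\xi_j^k$. This does not involve $Z_k$, and $S-S^k=U_k/\sqrt n$. Since $\mathrm E\{\xi_kf(S^k)\}=0$, Taylor expansion at $S$ gives
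$$
\mathrm E\{Sf(S)\}=n^{-1/2}\sum_k\mathrm E[\xi_k\{f(S)-f(S^k)\}]
=\frac1n\sum_k\mathrm E\{\xi_kU_kf'(S)\}+\mathcal R,
$$
where $|\mathcal R|\le n^{-1/2}\mathrm E(|\xi_1|U_1^2)$. Substituting $\xi_k=\delta_{kj}+\xi_k^j$ in each product $\xi_k\delta_{jk}$ gives the exact identity
$$
\frac1n\sum_k\xi_kU_k=V+\frac1n\sum_jQ_j .
$$

Each $\xi_k^j$ is free of $Z_j$, and each $\delta_{jk}$ is centred in $\{j\}$. Hence $Q_j$ is centred in $\{j\}$, and
$$
|\mathrm E\{Q_jf'(S)\}|=|\mathrm E[Q_j\{f'(S)-f'(S^j)\}]|\le2n^{-1/2}\mathrm E|Q_jU_j|.
$$
These relations bound $|\mathrm E\{f'(S)-Sf(S)\}|$ by the right-hand side of (2). ∎

## S3. Proof of Theorem 2

We first describe the effect of one observation on a fit. This controls $U_k$ and $Q_j$. A separate argument shows that $V$ and its estimate concentrate.

### S3.1 Adding one observation

Fix $m$ and suppress it. Let $\Gamma$ have rows $u_a^\top$, where $u_a$ runs over the $x_k$, $k\in A$, and the $p$ coordinate vectors. Then
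$$
F_A(\theta)=\sum_af_a(u_a^\top\theta),
$$
where each $f_a$ is a loss or a penalty. There are $O(n)$ rows, and $\|\Gamma\|^2\le1+\|X\|^2$.

Every Hessian of $F_A$ is at least $cI$. Therefore
$$
\|G_A\|\le c^{-1},\qquad \|\theta-\theta_A\|\le c^{-1}\|\nabla F_A(\theta)\|\quad\text{for all }\theta.
\tag{S3}
$$
Taking $\theta=0$ shows that $\|\theta_A\|/\sqrt n$ has bounded moments of every order. Consequently, so do $x^\top\theta_A$ and $\phi_A(Z)$ for an independent $Z$.

The function $s\mapsto s+L'(y,t+hs)$ has derivative at least one. Thus (9) has a unique solution, with $|s|\le|L'(y,t)|$. Implicit differentiation gives
$$
\partial_ts=-\frac{L''}{1+hL''},\qquad \partial_hs=s\,\partial_ts,
$$
where $L''$ is evaluated at $t+hs$. Since $L'''$ is bounded, $s$ and its derivatives up to order two are polynomially bounded in $(y,t,h)$ on $h\ge0$.

Parts (i) and (ii) of the next lemma are versions of the leave-one-out expansions in El Karoui (2018) and Rad and Maleki (2020). We prove them under the present conditions.

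**Lemma 2 (Effect of one observation).** *Let $k\notin A$ and $A'=A\cup\{k\}$. Put $v=\theta_{A'}-\theta_A$ and $\Delta=G_{A'}-G_A$.*

*(i) We have $\|v-s_A(Z_k)G_Ax_k\|\prec n^{-1/2}$, $\|v\|\prec1$ and $\|\Delta\|_F\prec1$.*

*(ii) Evaluate $L_k'$ and $L_k''$ at $(y_k,x_k^\top\theta_{A'})$, and put $\gamma_k=-L_k'/(1-L_k''x_k^\top G_{A'}x_k)$. Then $\gamma_k\prec1$ and $\|v-\gamma_kG_{A'}x_k\|\prec n^{-1/2}$.*

*(iii) Let $b$ and $M$ be functions of observations other than $Z_k$, with $\|b\|\prec1$ and $\|M\|\prec1$. Then $b^\top v\prec n^{-1/2}$ and $\operatorname{tr}(M\Delta)\prec1$.*

*(iv) If $l\notin A'$, then $\|\theta_{A\cup\{k,l\}}-\theta_{A\cup\{k\}}-\theta_{A\cup\{l\}}+\theta_A\|\prec n^{-1/2}$.*

*Proof of (i).* Write $s=s_A(Z_k)$, so $s\prec1$, and let $\tilde\theta=\theta_A+sG_Ax_k$. By (9), $L'(y_k,x_k^\top\tilde\theta)=-s$. Hence
$$
\nabla F_{A'}(\tilde\theta)=\nabla F_A(\tilde\theta)-\nabla F_A(\theta_A)-G_A^{-1}(\tilde\theta-\theta_A)=\Gamma^\top d,
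$$
where Taylor's theorem gives $|d_a|\le Cs^2(u_a^\top G_Ax_k)^2$. By (S1), $d_a\prec n^{-1}$, so $\|d\|\prec n^{-1/2}$. Applying (S3) to $F_{A'}$ proves the first claim. It follows that
$$
\|v\|\prec1,\qquad \max_a|u_a^\top v|\prec n^{-1/2}.
\tag{S4}
$$

The change in the Hessian is
$$
J=G_{A'}^{-1}-G_A^{-1}=L_k''x_kx_k^\top+\sum_a\chi_au_au_a^\top,\qquad
\chi_a=f_a''(u_a^\top\theta_{A'})-f_a''(u_a^\top\theta_A).
$$
Since $|\chi_a|\le C|u_a^\top v|$, we have
$$
\|J\|_F\le C\|x_k\|^2+C\|\Gamma\|^2\|\Gamma v\|\prec1.
$$
The identity $\Delta=-G_AJG_{A'}$ gives $\|\Delta\|_F\prec1$.

*Proof of (ii).* Let $H=\nabla^2F_A(\theta_{A'})=G_{A'}^{-1}-L_k''x_kx_k^\top$. We have $\nabla F_A(\theta_{A'})=-L_k'x_k$ and $\nabla F_A(\theta_A)=0$. Taylor expansion at $\theta_{A'}$ gives
$$
Hv=-L_k'x_k+\Gamma^\top d',\qquad |d_a'|\le C(u_a^\top v)^2.
$$
Thus $\|v+L_k'H^{-1}x_k\|\prec n^{-1/2}$ by (S4). The Sherman–Morrison formula gives
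$$
-L_k'H^{-1}x_k=\gamma_kG_{A'}x_k,\qquad \gamma_k=-L_k'(1+L_k''x_k^\top H^{-1}x_k).
$$
Finally, $x_k^\top\theta_{A'}=x_k^\top\theta_A+x_k^\top v\prec1$, so $\gamma_k\prec1$.

*Proof of (iii).* The bound on $b^\top v$ follows from (i) and (S1). For the trace, use
$$
\Delta=-G_AJG_A+G_AJG_AJG_{A'}.
$$
The second term contributes at most $c^{-3}\|M\|\|J\|_F^2\prec1$. With $N=G_AMG_A$, the first contributes
$$
-L_k''x_k^\top Nx_k-\sum_a\chi_a\,u_a^\top Nu_a .
$$
Here $x_k^\top Nx_k\prec1$ and $\max_a|u_a^\top Nu_a|\prec1$. The bound on fourth derivatives gives
$$
\chi_a=f_a'''(u_a^\top\theta_A)\,u_a^\top v+O\{(u_a^\top v)^2\}.
$$
The sum is therefore $(\Gamma^\top g)^\top v+O_\prec(1)$, where $g_a=f_a'''(u_a^\top\theta_A)\,u_a^\top Nu_a$. The vector $\Gamma^\top g$ does not involve $Z_k$, and its norm is $O_\prec(\sqrt n)$. The first claim of (iii) shows that $(\Gamma^\top g)^\top v\prec1$.

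*Proof of (iv).* Apply (i) to the addition of $l$ to $A'$ and to $A$. Up to an error of norm $O_\prec(n^{-1/2})$, the second difference equals
$$
s_{A'}(Z_l)G_{A'}x_l-s_A(Z_l)G_Ax_l .
$$
By (S1) and (i), $x_l^\top v$, $\|\Delta x_l\|$ and $x_l^\top\Delta x_l$ are all $O_\prec(n^{-1/2})$. The derivative bounds for $s$ then give $s_{A'}(Z_l)-s_A(Z_l)\prec n^{-1/2}$, which proves the claim. ∎

### S3.2 Loss differences and the normal approximation remainder

**Lemma 3 (Loss differences).** *Let $k,l\notin A$ be distinct, and let $Z$ be independent of the observations indexed by $A\cup\{k,l\}$. Put $A'=A\cup\{k\}$ and $v^m=\theta_{A'}^m-\theta_A^m$. For $A^*=A$ or $A^*=A'$,*
$$
\phi_{A'}(Z)-\phi_A(Z)=\sum_m\phi_{A^*,m}(Z)\,x^\top v^m+O_\prec(n^{-1})=O_\prec(n^{-1/2}).
\tag{S5}
$$
*Moreover,*
$$
R_{A'}-R_A\prec n^{-1},
\tag{S6}
$$
$$
\phi_{A\cup\{k,l\}}(Z)-\phi_{A\cup\{k\}}(Z)-\phi_{A\cup\{l\}}(Z)+\phi_A(Z)\prec n^{-1}.
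\tag{S7}
$$

*Proof.* By (S1), $x^\top v^m\prec n^{-1/2}$. Taylor's theorem and Condition 3 give (S5).

Average (S5) over $Z$, with $A^*=A$. The leading term becomes $\sum_mb_m^\top v^m$, where $b_m=\mathrm E_Z\{\phi_{A,m}(Z)x\}$. This vector is free of $Z_k$, and $\|b_m\|\prec n^{-1/2}$ by (S2). Lemma 2(iii) proves (S6).

For (S7), expand each loss to first order about the predictions from $A$. The remainders are $O_\prec(n^{-1})$. The linear terms combine into a second difference of the predictions, which is $O_\prec(n^{-1})$ by Lemma 2(iv) and (S1). ∎

Lemma 3, Lemma 2(ii) and (S1) imply, for $k\in A_j$,
$$
D_{jk}\prec n^{-1/2},\qquad \delta_{jk}-D_{jk}\prec n^{-1},\qquad \widetilde D_{jk}-D_{jk}\prec n^{-1}.
\tag{S8}
$$
The last bound uses the fact that the remainder in Lemma 2(ii), with $A'=A_j$, is independent of $Z_j$. Also, (S6) and the Efron–Stein inequality give
$$
\operatorname{var}(R_A)=O(n^{-1+\epsilon}).
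\tag{S9}
$$

**Lemma 4 (Remainder in the normal approximation).** *For every $\epsilon>0$,*
$$
\mathrm E(|\xi_1|U_1^2)+\mathrm E|Q_1U_1|=O(n^\epsilon).
$$

*Proof. The sum $U_k$.* For distinct $j,k,l$, let $\delta_{jk}^l$ be $\delta_{jk}$ computed after deleting observation $l$. It is centred in $\{j\}$ and free of $Z_l$. By (S7) and its average over $Z$, we have $\delta_{jk}-\delta_{jk}^l\prec n^{-1}$. Lemma 1 gives
$$
\mathrm E(\delta_{jk}\delta_{lk})=\mathrm E\{(\delta_{jk}-\delta_{jk}^l)(\delta_{lk}-\delta_{lk}^j)\}=O(n^{-2+\epsilon}).
$$
Together with $\mathrm E\delta_{jk}^2=O(n^{-1+\epsilon})$, this yields $\mathrm EU_k^2=O(n^\epsilon)$.

We also have $\xi_k\prec1$ and the crude bound $U_k\prec\sqrt n$. The event $|\xi_k|>n^\epsilon$ has probability smaller than any power of $n^{-1}$. Splitting on this event gives $\mathrm E(|\xi_k|U_k^2)=O(n^{2\epsilon})$.

*The sum $Q_j$.* For $k\in A_j$, let $v_k^m=\theta_{A_j}^m-\theta_{A_j\setminus\{k\}}^m$. Use (S8) and (S5), with $A^*=A_j$, to obtain
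$$
Q_j=\sum_m\phi_{A_j,m}(Z_j)\,x_j^\top b^m+O_\prec(1),\qquad
b^m=\sum_{k\in A_j}\xi_k^j\,v_k^m .
$$
The vector $b^m$ does not involve $Z_j$. Lemma 2(ii) expresses all the $v_k^m$ through the same matrix $G_{A_j}^m$. Therefore
$$
\|b^m\|\le\|G_{A_j}^m\|\,\|X\|\Big\{\sum_{k\in A_j}(\xi_k^j\gamma_k^m)^2\Big\}^{1/2}+O_\prec(\sqrt n)=O_\prec(\sqrt n).
$$
This operator-norm bound saves a factor $\sqrt n$ over the triangle inequality. Now (S1) gives $Q_j\prec1$, and Cauchy–Schwarz completes the proof. ∎

### S3.3 Concentration of the variance

The terms in $V$ are approximated by functions of one or two observations and of fits that exclude them. We treat these functions together.

Consider a list of fits $(\theta_b,G_b)$ of fixed length. Each is of the form $(\theta_A^m,G_A^m)$, and the sets $A$ may differ. For two points $Z=(x,y)$ and $Z'=(x',y')$, define
$$
\zeta=(x^\top\theta_b,\;x^\top G_bx)_b,\qquad
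\zeta'=(x'^\top\theta_b,\;x'^\top G_bx')_b,\qquad
w_b=\sqrt n\,x^\top G_bx'.
$$
Call $\psi(y,\zeta)$ *regular* if it is twice continuously differentiable in $\zeta$, with derivatives of orders zero to two bounded by a fixed polynomial in $\|y\|+\|\zeta\|$. The coordinates $x^\top G_bx$ are restricted to be nonnegative. We consider kernels
$$
W=\psi_1(y,\zeta)\qquad\text{or}\qquad W=\psi_1(y,\zeta)\,\psi_2(y',\zeta')\,w_bw_{b'},
\tag{S10}
$$
with $\psi_1,\psi_2$ regular.

**Lemma 5 (Concentration of held-out kernels).** *Let $\mathcal E$ be a nonrandom family of singletons or of pairs, with each index in at most $C|\mathcal E|/n$ members. For $e\in\mathcal E$, let $W_e$ be a kernel (S10) evaluated at the observations in $e$, using fits whose training sets are disjoint from $e$. Then*
$$
\operatorname{var}\Big(|\mathcal E|^{-1}\sum_{e\in\mathcal E}W_e\Big)=O(n^{-1+\epsilon}).
$$

*Proof.* Let $\overline W_e$ be the conditional mean of $W_e$ given the observations outside $e$, and put $\eta_e=W_e-\overline W_e$.

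*Fluctuation about the conditional mean.* By (S1), all arguments of $W_e$ are $O_\prec(1)$, so $\eta_e\prec1$. Delete an observation $l\notin e$ from every training set containing it. Let $v_b$ and $\Delta_b$ be the original fit and inverse Hessian minus their versions after deletion. By Lemma 2(i) and (S1),
$$
x^\top v_b\prec n^{-1/2},\qquad x^\top\Delta_bx\prec n^{-1/2},\qquad \sqrt n\,x^\top\Delta_bx'\prec n^{-1/2},
\tag{S11}
$$
and likewise with $x$ and $x'$ interchanged. The deletion therefore changes $W_e$ and $\eta_e$ by $O_\prec(n^{-1/2})$.

For disjoint $e$ and $e'$, apply Lemma 1 with $e'$ deleted from $\eta_e$ and $e$ deleted from $\eta_{e'}$. It gives $\mathrm E(\eta_e\eta_{e'})=O(n^{-1+\epsilon})$. Only a fraction $O(1/n)$ of the pairs $(e,e')$ overlap. The average of the $\eta_e$ thus has second moment $O(n^{-1+\epsilon})$.

*Fluctuation of the conditional mean.* Expand $W_e$ to first order in its scalar arguments, about the fits with $l$ deleted. By (S11), the remainder is $O_\prec(n^{-1})$. Averaging over the observations in $e$ shows that the change in $\overline W_e$ is
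$$
\sum_b\{g_b^\top v_b+\operatorname{tr}(M_b\Delta_b)\}+O_\prec(n^{-1}),
\tag{S12}
$$
where $g_b$ and $M_b$ do not involve $Z_l$.

The arguments $x^\top\theta_b$ and $x'^\top\theta_b$ contribute to $g_b$. The first bound in (S2) gives $\|g_b\|\prec n^{-1/2}$. The arguments $x^\top G_bx$ and $x'^\top G_bx'$ contribute matrices of operator norm $O_\prec(n^{-1})$ to $M_b$, by the second bound in (S2).

For the argument $w_b$, independence of the two points gives
$$
n\,\mathrm E_{Z,Z'}\{\psi_1\psi_2\,(x^\top\Delta_bx')(x'^\top G_{b'}x)\}
=n\operatorname{tr}(\Delta_bB_2G_{b'}B_1),
$$
where $B_i=\mathrm E_Z\{\psi_i(y,\zeta)xx^\top\}$. By (S2), $\|nB_2G_{b'}B_1\|\prec n^{-1}$. The argument $w_{b'}$ is treated in the same way.

Hence $\|M_b\|\prec n^{-1}$, and Lemma 2(iii) shows that (S12) is $O_\prec(n^{-1})$. The Efron–Stein inequality gives $\operatorname{var}(\overline W_e)=O(n^{-1+\epsilon})$. The same bound holds for the average of the $\overline W_e$. ∎

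### S3.4 Studentization and completion

*Proof of Theorem 2. The diagonal term.* Apply Lemma 5 to the kernels $\phi$ and $\phi^2$. The averages of $\ell_j$ and $\ell_j^2$ are within $O(n^{-1/2+\epsilon})$ of their means in $L^2$. By (S9), the same holds for each $R_{A_j}$, whose mean is $\mathrm E\ell_1$. Also,
$$
\operatorname{var}(\ell_1)=\tau^2+\operatorname{var}(R_{A_1}).
$$
Expanding the squares and applying Cauchy–Schwarz therefore gives
$$
\mathrm E|\hat\tau^2-\tau^2|+\mathrm E\Big|\frac1n\sum_j\xi_j^2-\tau^2\Big|=O(n^{-1/2+\epsilon}).
\tag{S13}
$$

*The cross term.* Let $j$ and $k$ lie in different folds. Put $A=A_j\setminus\{k\}$ and $\bar A=A_k\setminus\{j\}$; both sets exclude $j$ and $k$. By (S5), Lemma 2(i) and (S1),
$$
D_{jk}=\sum_m\phi_{A,m}(Z_j)\,s_A^m(Z_k)\,x_j^\top G_A^mx_k+O_\prec(n^{-1}).
$$
Multiplying by the corresponding expansion of $D_{kj}$ gives
$$
\begin{aligned}
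nD_{jk}D_{kj}=\sum_{m,m'}&\{\phi_{A,m}(Z_j)\,s_{\bar A}^{m'}(Z_j)\}\{\phi_{\bar A,m'}(Z_k)\,s_A^m(Z_k)\}\\
&\times n\,(x_j^\top G_A^mx_k)(x_j^\top G_{\bar A}^{m'}x_k)+O_\prec(n^{-1/2}).
\end{aligned}
\tag{S14}
$$
Each summand is a kernel of the second type in (S10). Regularity follows from Condition 3 and the derivative bounds for $s$. By (S8), the same expansion holds for $n\delta_{jk}\delta_{kj}$ and $n\widetilde D_{jk}\widetilde D_{kj}$.

By symmetry, $\kappa=n(1-1/K)\,\mathrm E(\delta_{jk}\delta_{kj})$ for every such pair. Apply Lemma 5 to $\mathcal P$ and to the family of all eligible pairs. It yields
$$
\mathrm E|\hat\kappa-\kappa|+\mathrm E\Big|\frac1n\sum_{j\ne k}\delta_{jk}\delta_{kj}-\kappa\Big|=O(n^{-1/2+\epsilon}).
\tag{S15}
$$

*The normal limit.* Equations (S13) and (S15) prove the first bound in (5), and give $\mathrm E|V-\sigma^2|=O(n^{-1/2+\epsilon})$. Theorem 1 and Lemma 4 then prove (6).

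Adding the $n/K$ observations of a fold one at a time and using (S6) gives $R_{[n]}-R_{A_j}\prec1/K$. This proves the second bound in (5). For $K=n$, replacing $\mathrm{Err}$ by $R_{[n]}$ changes $S$ by $O_\prec(n^{-1/2})$, so (6) is preserved.

*Studentization.* The Kolmogorov distance to the standard normal law is at most $2d_W^{1/2}$. By (5) and Markov's inequality,
$$
\operatorname{pr}(|\hat\sigma^2/\sigma^2-1|>n^{-1/4})=O(n^{-1/4+\epsilon}).
$$
Finally, $\sup_z|\Phi(az)-\Phi(z)|\le C|a-1|$ for $1/2\le a\le2$. These three facts prove (7) for either target. ∎

*Proof of Corollary 1.* As in Hu, Li and Li (2025), we use an exact identity for the ratio:
$$
\hat T(\hat r^2-r^2)=-\Big\{\widehat{\mathrm{Err}}-\mathrm{Err}-\frac{\mathrm{Err}}T(\hat T-T)\Big\}.
$$
The constant $b$ is bounded, and $\mathrm{Err}/T-b=O_P(n^{-1/2+\epsilon})$ by (S9). Moreover,
$$
\hat T-T=O_P(n^{-1/2}),\qquad
\hat T=\frac1n\sum_j\|y_j-\mathrm Ey\|^2+O_P(n^{-1}).
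$$
Up to $O_P(n^{-1+\epsilon})$, the expression in braces is therefore the cross-validation error for the loss $\|y-t\|^2-b\|y-\mathrm Ey\|^2$.

This loss satisfies Condition 3 and has the same $D_{jk}$ and $\widetilde D_{jk}$ as squared error. Replacing $(b,\mathrm Ey)$ by $(1-\hat r^2,\bar y)$ changes its empirical variance by $o_P(1)$. Theorem 2 and Slutsky's theorem complete the proof. ∎

## S4. Proofs of Theorem 3 and Corollary 2

*Proof of Theorem 3. The trace formula.* For $K=n$ and $(j,k)=(1,2)$, both training sets in (S14) equal $A=\{3,\ldots,n\}$. Put
$$
a_A(Z)=\phi'(y,x^\top\theta_A)\,s_A(Z).
$$
The leading term of (S14) is $n\,a_A(Z_1)a_A(Z_2)(x_1^\top G_Ax_2)^2$. Its conditional mean given the training data is
$$
n\operatorname{tr}\{(G_AB_A)^2\}=n\|G_A^{1/2}B_AG_A^{1/2}\|_F^2,
$$
because $B_A$ is symmetric. This proves (10).

*The lower bound.* Suppose that $\phi=L$. Let $A'=\{2,\ldots,n\}$, $t=x_1^\top\theta_{A'}$ and $t'=x_1^\top\theta_{[n]}$. Optimality of the two fits implies $L(y_1,t')\le L(y_1,t)$. Convexity and Lemma 2(i) give
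$$
0\le L(y_1,t)-L(y_1,t')\le-L'(y_1,t)(t'-t)
=-a_{A'}(Z_1)\,x_1^\top G_{A'}x_1+O_\prec(n^{-1/2}).
$$
By (S11), replacing $A'$ by $A$ on the right costs another $O_\prec(n^{-1/2})$.

By symmetry and (S6), $\mathrm E\{L(y_1,t)-L(y_1,t')\}=\omega+O(n^{-1+\epsilon})$. Hence
$$
|\omega|\le|\mathrm E\operatorname{tr}(G_AB_A)|+O(n^{-1/2+\epsilon}).
$$
Cauchy–Schwarz gives $\|G_A^{1/2}B_AG_A^{1/2}\|_F^2\ge\{\operatorname{tr}(G_AB_A)\}^2/p$. Now (10), Jensen's inequality and $p\ge cn$ prove (11). ∎

*Proof of Corollary 2.* Conditions 1–3 hold. Let $A=\{3,\ldots,n\}$, and write
$$
d=\theta^*-\theta_A,\qquad h=x^\top G_Ax,\qquad \hat\mu_i=n^{-1}\operatorname{tr}(G_A^i).
$$
Given the training data, the residual $y-x^\top\theta_A$ is centred Gaussian with variance $R_A$. With $\bar R=\mathrm ER_A$, equations (S6) and (S9) give $\tau^2=2\bar R^2+o(1)$. Here $\bar R$ is bounded and is at least the noise variance.

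Equation (9) gives $s=(y-t)/(1+h)$. Consequently,
$$
B_A=-2\,\mathrm E_Z\left\{\frac{(y-x^\top\theta_A)^2}{1+h}\,xx^\top\right\},\qquad
\mathrm E_Z\{(y-x^\top\theta_A)^2xx^\top\}=\frac{R_A}nI+\frac2{n^2}dd^\top .
$$
The Gaussian quadratic form $h$ satisfies $h-\hat\mu_1\prec n^{-1/2}$. By (S2), replacing $h$ by $\hat\mu_1$ changes $B_A$ by $O_\prec(n^{-3/2})$ in operator norm, and hence by $O_\prec(n^{-1})$ in Frobenius norm. The rank-one term also has Frobenius norm $O_\prec(n^{-1})$. Therefore
$$
n\|G_A^{1/2}B_AG_A^{1/2}\|_F^2=\frac{4R_A^2\,\hat\mu_2}{(1+\hat\mu_1)^2}+O_\prec(n^{-1/2}).
$$

By the theorem of Marchenko and Pastur (1967) at aspect ratio one, $\hat\mu_1$ converges in probability to the positive root $\mu$ of $\mu(1+\mu)=1/\lambda$. Likewise,
$$
\hat\mu_2\to-\frac{\mathrm d\mu}{\mathrm d\lambda}=\frac{\mu^2(1+\mu)^2}{1+2\mu}
$$
in probability. Since $0\le\hat\mu_i\le\lambda^{-i}$, equations (S9) and (10) give
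$$
\kappa=\frac{4\bar R^2\mu^2}{1+2\mu}+o(1).
$$
Dividing by $\tau^2=2\bar R^2+o(1)$ completes the proof. ∎
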